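\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Traces of Thin Semigroups]{Traces of Thin Semigroups:\\ Levels of Distribution Away from Dimension One}
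\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the semigroup in $\SL_2(\Z)$ attached to continued fractions with partial quotients in a finite alphabet of dimension $\delta$. Bourgain and Kontorovich showed that its traces have exponent of distribution $1/3-\eps$ once $\delta$ is close enough to $1$. We obtain the exponent $\delta/2-\eps$ for every $\delta\ge 2/3$, and an explicit exponent for every $\delta>1/2$. The value $\delta/2$ is the one that an optimal spectral gap would give. Away from finitely many primes, the estimate holds for the full norm ball and uniformly in the residue class. The main new input is that, on average over $q$, reduction modulo $q$ is essentially injective on the elements of norm up to $q^{3/2}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the distribution in arithmetic progressions of the traces of a continued fraction semigroup. Bourgain and Kontorovich \cite{BK18} reached the exponent of distribution $1/3$ for semigroups of dimension very near $1$. Our goal is to replace this hypothesis by an explicit and much weaker one, and at the same time to raise the exponent; see \S\ref{sec:statements}.

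\subsection{Low-Lying Geodesics and Their Traces}

Fix a finite alphabet $\cA\subset\mathbb N$ with at least two letters, and put
\[
g_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad S=\{g_ag_b:a,b\in\cA\}.
\]
Let $\Gamma_\cA\subset\SL_2(\Z)$ be the semigroup generated by $S$. Let $\delta\in(0,1)$ be the Hausdorff dimension of the set of numbers whose partial quotients all lie in $\cA$. By Hensley \cite{Hen89},
\begin{equation}\label{eq:hensley}
\#\{\gamma\in\Gamma_\cA:\|\gamma\|<N\}\asymp N^{2\delta}.
\end{equation}
The closed geodesics on the modular surface which correspond to elements $\gamma\in\Gamma_\cA$ stay in a fixed compact set. They are defined over the fields $\mathbb Q(\sqrt{(\tr\gamma)^2-4})$. McMullen's questions \cite{McM09} on such geodesics in a given field therefore lead to the set
\[
\cT_\cA=\{\tr\gamma:\gamma\in\Gamma_\cA\}.
\]
In \cite{BK18}, a local-global conjecture for $\cT_\cA$ is formulated in the range $\delta>1/2$, and the level of distribution is proposed as a measure of progress. Roughly, $\cT_\cA$ has \emph{exponent of distribution} $\alpha$ if, with suitable weights, the traces up to $N$ are divisible by $q$ with the expected frequency, on average over square-free $q\le N^\alpha$. The definition is recalled in \S\ref{sec:level}.

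\subsection{Earlier Work}

The Affine Sieve \cite{BGS10,BGS11} gives some very small $\alpha>0$. The main theorem of \cite{BK18} gives $\alpha=1/3-\eta$ provided that $\delta>\delta_0(\eta)$, and hence infinitely many traces with at most four prime factors. The threshold $\delta_0<1$ is effective but is not computed. It depends on the spectral gap of the alphabet $\{1,2\}$, because the proof enlarges $\Gamma_\cA$ to $\SL_2(\Z)$ at a cost $N^{O(1-\delta)}$, which that gap has to pay for. The same feature is present in \cite{BK17,BK16}. We know of no published improvement of either the exponent or the range.

Explicit spectral gaps for thin groups were found by Gamburd \cite{Gam02} for $\delta>5/6$ and by Calder\'on and Magee \cite{CM} for $\delta>4/5$. Both follow the counting method of Sarnak and Xue \cite{SX91}. Soares \cite{Soa} studied Hecke covers on average over prime levels. The recent work on Zaremba's conjecture \cite{Shk,Zha} concerns a matrix entry rather than the trace, and large alphabets.

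\subsection{Statements of the Main Theorems}\label{sec:statements}

For $\delta>1/2$ define
\begin{equation}\label{eq:k}
k=k(\delta)=\left\lceil\frac{\delta}{2\delta-1}\right\rceil .
\end{equation}
Thus $k=2$ for $\delta\ge2/3$, $k=3$ for $3/5\le\delta<2/3$, and so on.

\begin{thm}\label{thm:main}
Suppose that $\delta>1/2$ and that $\cA$ contains two consecutive integers. Then $\cT_\cA$ has exponent of distribution $\alpha$ for every $\alpha<\delta/k$. In particular, if $\delta\ge2/3$, then every
\[
\alpha<\delta/2
\]
is an exponent of distribution.
\end{thm}

The condition on consecutive integers only serves to exclude bad primes. It holds for the alphabets of \cite{BK18}, which contain $1$ and $2$. So the conclusion of the main theorem of \cite{BK18} is already true at $\delta=2/3$. The exponent exceeds $1/3$ for every larger $\delta$, and tends to $1/2$ as $\delta\to1$.

\begin{cor}\label{cor:ap}
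Suppose that $\cA$ contains two consecutive integers. Then $\cT_\cA$ contains infinitely many integers with at most $R$ distinct prime factors, where $R=4$ if $\delta\ge2/3$, and $R=3$ if $\delta>16/23=0.6956\ldots$
\end{cor}

For instance, $R=3$ applies to $\cA=\{1,2,3\}$, which has $\delta=0.7056\ldots$ \cite{Jen04}.

As in \cite{BK18}, Theorem \ref{thm:main} uses specially constructed weights. We can also do without them. The next result is a Bombieri--Vinogradov theorem for the norm ball itself, valid for every alphabet with $\delta>1/2$. Let $\beta(q,r)$ be the proportion of elements of $\SL_2(\Z/q\Z)$ with trace $r$.

\begin{thm}\label{thm:ball}
Suppose that $\delta>1/2$. There is an integer $q_0=q_0(\cA)\ge1$ such that, for every $0<\alpha<\delta/k$ and some $c=c(\cA,\alpha)>0$,
\[
\sum_{\substack{q\le N^\alpha,\ (q,q_0)=1\\ q\ \mathrm{square\text{-}free}}}\ \max_{r \bmod q}\
\Bigg|\sum_{\substack{\gamma\in\Gamma_\cA\\ \|\gamma\|<N}}\Big(\one_{\{\tr\gamma\equiv r\ (q)\}}-\beta(q,r)\Big)\Bigg|\ \ll\ N^{2\delta-c}.
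\]
\end{thm}

\begin{rmk}
A square-root error term in each residue class of $\SL_2(\Z/q\Z)$ leads to the exponent $\delta/3$; see \cite[\S2.2]{BK18}. We reach this for $\delta\ge3/5$. Square-root cancellation in operator norm, in every non-trivial representation, leads to $\delta/2$; see Remark \ref{rmk:ram}. We reach this for $\delta\ge2/3$. We have not been able to prove Theorem \ref{thm:ball} with $\delta/2$ for $1/2<\delta<2/3$, and the truth is presumably any exponent below $1$.
\end{rmk}

For the alphabet $\{1,2\}$ one has $\delta=0.5312\ldots$ and $k=9$. Here the exponent $\delta/2$ can still be had on a sparser family of even traces, by means of a construction of Mercat \cite{Mer13}.

\begin{thm}\label{thm:half}
If $\{1,2\}\subset\cA$, then the set $\{n:2n\in\cT_\cA\}$ has exponent of distribution $\alpha$ for every $\alpha<\delta/2$.
\end{thm}

Theorems \ref{thm:main} and \ref{thm:ball} rest on the following count, which needs no assumption on $\delta$.

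\begin{thm}\label{thm:coll}
For every alphabet $\cA$ and all $Q\ge1$ and $1\le X\le Q^2$,
\[
\sum_{Q\le q<2Q}\#\{\xi,\xi'\in\Gamma_\cA:\ \|\xi\|,\|\xi'\|\le X,\ \xi\equiv\xi'\ (q)\}
\ \ll\ Q^\eps X^{2\delta}\Big(Q+\frac{X^2}{Q^2}\Big).
\]
\end{thm}

For $X\le Q^{3/2}$ this is the contribution of the diagonal $\xi=\xi'$, up to the factor $Q^\eps$.

\subsection{Organization}

Section \ref{sec:ingr} contains the definitions, an outline, and the results that we quote. In \S\ref{sec:init} the error terms are reduced to counting congruent pairs. Granting the bound for such pairs, we prove Theorem \ref{thm:main} in \S\ref{sec:pfmain} and Theorem \ref{thm:ball} in \S\ref{sec:pfball}. That bound and Theorem \ref{thm:coll} are proved in \S\ref{sec:coll}. Theorem \ref{thm:half} is proved in \S\ref{sec:half}.

\subsection{Notation}

We write $q\sim Q$ for $Q\le q<2Q$, and $\sum^\flat$ for a sum over square-free integers. The Frobenius norm of a matrix $\gamma$ is $\|\gamma\|$, and its transpose is ${}^t\gamma$. The \emph{content} of an integer matrix is the gcd of its entries. Put $G_q=\SL_2(\Z/q\Z)$. Representations $\pi$ of $G_q$ are unitary, with character $\chi_\pi$. For a finitely supported function $f$ on $\SL_2(\Z)$, we put $\pi(f)=\sum_\gamma f(\gamma)\pi(\gamma)$. The positive constants $c,C$ and the arbitrarily small $\eps>0$ may change from line to line. Constants may depend on $\cA$, on $\eps$, and on fixed exponents such as $\alpha$.

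\section{Levels of Distribution and Ingredients}\label{sec:ingr}

\subsection{Levels of Distribution}\label{sec:level}

We follow \cite[\S2.1]{BK18}. A set $\cT\subset\mathbb N$ has exponent of distribution $\alpha$ if, for large $N$, there is a non-negative sequence $\fA=\{a_N(n)\}$ supported on $\cT\cap[1,N]$, of total mass $|\fA|>0$, such that
\begin{equation}\label{eq:level}
\sumf_{q\le N^\alpha}\Big|\sum_{n\equiv0\,(q)}a_N(n)-\beta(q)|\fA|\Big|\ll_A\frac{|\fA|}{(\log N)^A}\qquad\text{for all }A\ge1 .
\end{equation}
Here $\beta$ must be multiplicative and satisfy
\begin{equation}\label{eq:linear}
\prod_{w\le p<z}(1-\beta(p))^{-1}\ll\frac{\log z}{\log w}\qquad(2\le w<z).
\end{equation}
We will always save a power of $N$ in \eqref{eq:level}.

\subsection{The Main Ideas}

This outline is not used in the proofs. As in \cite{BK18}, we write $\gamma=\xi\omega$ and estimate a bilinear form. We detect the condition on the trace with the irreducible characters of $G_q$ rather than with additive characters. These representations have dimension about $q$, a fact exploited in this way since \cite{SX91}. It then suffices that two random elements of norm $X=N^{1/2}$ be congruent modulo $q$ with probability at most about $q^{-2}$, on average over $q$. This forces $X^{2\delta}\ge q^2$, that is, $q\le N^{\delta/2}$. If the probability is bounded with a loss of only $q^\eps$, then any spectral gap, however small, finishes the proof. This is why $\delta$ need not be near $1$.

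Counting the quotients $\xi^{-1}\xi'$ inside the principal congruence subgroup of $\SL_2(\Z)$, as in \cite{SX91,Gam02,CM}, would be good enough only for $\delta\ge4/5$. Instead we switch to a complementary modulus. If $\xi'-\xi=qM$, then $\xi$ satisfies a congruence modulo $\det M$, which has size about $(X/q)^2$. This congruence involves only the action of $\xi$ on a projective line. After Cauchy--Schwarz, it is enough to know that a matrix has few fixed points there, and this costs nothing in a thin semigroup. For $\delta<2/3$ we then lengthen the words step by step, using the orthogonality of characters.

\subsection{Words}

From now on $\Gamma=\Gamma_\cA\cup\{I\}$. This is a free monoid on $S$. Lengths $|\gamma|$, prefixes and suffixes refer to $S$. Let $K(\gamma)$ be the upper left entry of $\gamma\in\Gamma$. All entries of $\gamma$ lie in $[0,K(\gamma)]$, and
\begin{equation}\label{eq:K}
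K(u)K(v)\le K(uv)\le2K(u)K(v),\qquad K(\gamma)\ge2^{|\gamma|},\qquad K(\gamma)\asymp\|\gamma\|=\|\gamma^{-1}\| .
\end{equation}
For $X\ge1$ put $B(X)=\{\gamma\in\Gamma:K(\gamma)\le X\}$, so that $|B(X)|\asymp X^{2\delta}$ by \eqref{eq:hensley}.

To \emph{cut $\gamma$ at scale} $Y\ge1$ is to write $\gamma=u\omega$, where $u$ is the longest prefix with $K(u)\le Y$. Then $K(\omega)\ll1+K(\gamma)/Y$, and $K(u)\asymp Y$ if $K(\gamma)\gg Y$. One can cut from the right in the same way. In particular,
\begin{equation}\label{eq:cover}
\one_{B(XY)}\le\one_{B(X)}*\one_{B(CY)}\qquad(X,Y\ge1).
\end{equation}
Let $\|f\|_{(q)}$ be the $\ell^2$ norm of the push-forward of $f$ to $G_q$, and set
\[
C_q(X)=\|\one_{B(X)}\|_{(q)}^2=\#\{\xi,\xi'\in B(X):\xi\equiv\xi'\ (q)\},\qquad P_q(X)=X^{-4\delta}C_q(X).
\]

\begin{lem}\label{lem:mono}
If $X,Y\ge1$ and $Y\ll X$, then $P_q(X)\ll P_q(Y)$. Moreover $P_q(X)\ll X^{-2\delta}+q^{-2\delta}$.
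\end{lem}

\begin{proof}
For $Y\le X$ the first claim follows from \eqref{eq:cover} and Young's inequality on $G_q$. For $X<Y\ll X$ it is trivial. If $Y<q$, then reduction modulo $q$ is injective on $B(Y)$, so $P_q(Y)\ll Y^{-2\delta}$. For $q\ge2$ take $Y=\min(X,q/2)$; the case $q=1$ is trivial.
\end{proof}

\subsection{Expansion}

We need expansion only in qualitative form.

\begin{lem}\label{lem:gap}
There is $q_0\ge1$ with the following property. For each $c_0>0$ there is $\rho<1$ such that
\[
\Big\|\sum_{s\in S}w(s)\pi(s)\Big\|_\op\le\rho\sum_{s\in S}w(s)
\]
for all $w:S\to[c_0,1]$, all square-free $q$ coprime to $q_0$, and all non-trivial irreducible representations $\pi$ of $G_q$. If $\cA$ contains two consecutive integers, one may take $q_0=1$.
\end{lem}

\begin{proof}
Let $a$ and $a+h$ be distinct letters, and put $U=\mat1101$ and $V={}^tU$. Among the elements $s^{-1}s'$ with $s,s'\in S$ are
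\[
(g_ag_a)^{-1}g_ag_{a+h}=V^h,\qquad (g_ag_a)^{-1}g_{a+h}g_a=V^{-a}U^hV^a .
\]
They generate a conjugate of $\langle U^h,V^h\rangle$. This group is Zariski dense, and it maps onto $G_q$ when $(q,h)=1$. Its Cayley graphs modulo square-free $q$ coprime to some $q_0$ form an expander family, by Bourgain, Gamburd and Sarnak \cite{BGS10}. If $h=1$ the group is $\SL_2(\Z)$, and this holds for all $q$ by Selberg's theorem \cite{Sel65}. Hence for each unit vector $v$ there are $s,s'\in S$ with $\|\pi(s)v-\pi(s')v\|\gg1$. The claim follows from the parallelogram law.
\end{proof}

For Theorem \ref{thm:ball} only, we also use the counting theorem of Magee, Oh and Winter \cite[Theorems 1 and 2, and \S3]{MOW19}. It states that there are $q_0\ge1$ and $c_\Gamma,C,\Theta>0$ such that, for $(q,q_0)=1$ and $g\in G_q$,
\begin{equation}\label{eq:MOW}
\#\{\gamma\in\Gamma:\|\gamma\|<N,\ \gamma\equiv g\ (q)\}=\frac{c_\Gamma N^{2\delta}}{|G_q|}+O(q^CN^{2\delta-\Theta}).
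\end{equation}

\section{Initial Manipulations}\label{sec:init}

Let $q$ be square-free. The irreducible representations of $G_q$ are the products $\pi=\bigotimes_{p\mid q}\pi_p$. Call $\pi$ \emph{primitive} if no $\pi_p$ is trivial, and let $\widehat G_q^*$ be the set of primitive $\pi$. Each irreducible representation of $G_q$ comes from $\widehat G_d^*$ for a unique $d\mid q$. The character table of $G_p$ \cite[\S5.2]{FH91} shows that $(p-1)/2\le\dim\pi_p\le p+1$ for non-trivial $\pi_p$. Hence
\begin{equation}\label{eq:dim}
d^{1-\eps}\ll\dim\pi\ll d^{1+\eps}\qquad(\pi\in\widehat G_d^*).
\end{equation}
For a finitely supported function $\mu$ on $\Gamma$, put
\[
E_\mu(q)=\max_{r\bmod q}\Big|\sum_\gamma\mu(\gamma)\big(\one_{\{\tr\gamma\equiv r\,(q)\}}-\beta(q,r)\big)\Big|,\qquad
F_\mu(d)=\sum_{\pi\in\widehat G_d^*}|\tr\pi(\mu)| .
\]

\begin{lem}\label{lem:char}
For square-free $q$ we have $\beta(q,r)\ll q^{-1+\eps}$. For any $q_0\ge1$ and $\cQ\ge1$,
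\[
\sumf_{\substack{q\le\cQ\\(q,q_0)=1}}E_\mu(q)\ll\cQ^\eps\sumf_{\substack{1<d\le\cQ\\(d,q_0)=1}}\frac{F_\mu(d)}d .
\]
\end{lem}

\begin{proof}
Expand the class function $\one_{\{\tr g\equiv r\}}$ on $G_q$ as $\sum_\pi c_\pi\chi_\pi(g)$, where
\[
c_\pi=\frac1{|G_q|}\sum_{\tr g\equiv r}\overline{\chi_\pi(g)} .
\]
The trivial representation has coefficient $\beta(q,r)$, and $c_\pi$ is a product over the primes $p\mid q$.

For $p\ge5$ the character table gives the following. If $r\not\equiv\pm2$, the elements of trace $r$ form one conjugacy class, of size at most $p(p+1)$, on which $|\chi|\le2$. If $r\equiv\pm2$, they consist of $\pm I$, where $|\chi|\le p+1$, and two classes of size $(p^2-1)/2$. The sum of the values of $\chi$ on these two classes has modulus at most $2$.

So each local factor is $O(1/p)$, and $c_\pi\ll q^{-1+\eps}$. Thus $E_\mu(q)\ll q^{-1+\eps}\sum_{1<d\mid q}F_\mu(d)$. Now sum over $q$.
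\end{proof}

\begin{lem}\label{lem:HS}
If $d$ is square-free and $|f_1|,|f_2|\le\one_{B(X)}$, then
\[
\sum_{\pi\in\widehat G_d^*}\|\pi(f_1)\|_\HS\|\pi(f_2)\|_\HS\ll d^{2+\eps}X^{4\delta}P_d(X).
\]
\end{lem}

\begin{proof}
By Plancherel's formula, $\sum_\pi\dim\pi\,\|\pi(f_i)\|_\HS^2=|G_d|\,\|f_i\|_{(d)}^2\le d^3C_d(X)$. Apply \eqref{eq:dim} and Cauchy--Schwarz.
\end{proof}

What remains is the following estimate, whose proof we postpone to \S\ref{sec:coll}. When $\delta\ge2/3$ it is the case $X=Q^{1/\delta}$ of Theorem \ref{thm:coll}, combined with Lemma \ref{lem:mono}.

\begin{prop}\label{prop:flat}
Let $\delta>1/2$ and let $k$ be as in \eqref{eq:k}. If $X^{2\delta}\ge Q^k\ge1$, then
\[
\sumf_{q\sim Q}P_q(X)\ll Q^{-1+\eps}.
\]
\end{prop}

\section{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}

\subsection{The Sifting Set}

Fix a small $\eta>0$ and put $X=N^{1/2-\eta}$. Let $\ell$ be the largest integer such that all words of length $\ell$ lie in $B(N^\eta)$, and let $\aleph$ be the set of these words. Then $\ell\asymp\log N$. By Lemma \ref{lem:gap} with $q_0=1$, there is $c=c(\cA,\eta)>0$ such that
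\begin{equation}\label{eq:aleph}
\|\pi(\one_\aleph)\|_\op\le\rho^\ell|\aleph|\ll N^{-c}|\aleph|
\end{equation}
for all square-free $q$ and all non-trivial irreducible representations $\pi$ of $G_q$. As in \cite{BK18}, we use a triple product:
\[
\mu=\one_{B(X)}*\one_\aleph*\one_{B(X)},\qquad a_N(n)=\sum_{\tr\gamma=n}\mu(\gamma).
\]
By \eqref{eq:K}, the sequence is supported on $\cT_\cA\cap[1,8N^{1-\eta}]$. Its mass is $|\fA|\asymp|\aleph|X^{4\delta}$. We take $\beta(q)=\beta(q,0)$. This is multiplicative, with $\beta(p)=(p+\chi_4(p))/(p^2-1)<1$, where $\chi_4$ is the non-trivial character modulo $4$. So \eqref{eq:linear} holds.

\subsection{The Error Terms}

We have $|\tr\pi(\mu)|\le\|\pi(\one_\aleph)\|_\op\|\pi(\one_{B(X)})\|_\HS^2$. For $d>1$, \eqref{eq:aleph} and Lemma \ref{lem:HS} therefore give
\[
F_\mu(d)\ll N^{-c}|\fA|\,d^{2+\eps}P_d(X).
\]
Let $\cQ=X^{2\delta/k}=N^{(1-2\eta)\delta/k}$. By Lemma \ref{lem:char} and Proposition \ref{prop:flat},
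\[
\sumf_{q\le\cQ}E_\mu(q)\ll N^{-c+\eps}|\fA|\max_{1\le D\le\cQ}D\sumf_{d\sim D}P_d(X)\ll N^{-c+\eps}|\fA| .
\]
Since $\eta$ is arbitrary, Theorem \ref{thm:main} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:ap}]
We use Greaves's weighted sieve \cite[Chapter 5]{Gre01}. Suppose that \eqref{eq:level} holds with $\beta(p)=1/p+O(p^{-2})$ and $\beta(p)<1$, and that $1/\alpha<R-1/8$ for an integer $R\ge2$. Then for large $N$ the support of $\fA$ contains an integer with at most $R$ distinct prime factors. For $\delta\ge2/3$ we may take $1/\alpha$ arbitrarily near $2/\delta\le3$, and $2/\delta<23/8$ if $\delta>16/23$. The least element of the support tends to infinity with $\ell$, so infinitely many integers arise.
\end{proof}

\begin{rmk}\label{rmk:ram}
Let $\mu$ be the indicator of the ball of radius $N$, and suppose that $\|\pi(\mu)\|_\op\ll N^{\delta+\eps}$ for all non-trivial irreducible $\pi$. Then $F_\mu(d)\ll d^{2+\eps}N^{\delta+\eps}$, and Lemma \ref{lem:char} gives the total error $\cQ^2N^{\delta+\eps}$. This is a saving precisely up to the exponent $\delta/2$.
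\end{rmk}

\section{Proof of Theorem \ref{thm:ball}}\label{sec:pfball}

Choose $q_0$ so that Lemma \ref{lem:gap} and \eqref{eq:MOW} both hold. In this section all moduli are square-free and coprime to $q_0$.

\subsection{A Power Saving in Proposition \ref{prop:flat}}

The ball contains no independent block like $\aleph$, so we feed the spectral gap into $P_q$. The device of freezing long subwords is taken from the appendix to \cite{MOW19}.

\begin{lem}\label{lem:gain}
There is $c>0$ such that $P_q(XY)\ll Y^{-c}P_q(X)+Y^2q^{-3}$ for $1\le Y\le X$.
\end{lem}

\begin{proof}
Fix a large integer $L$. By Lemma \ref{lem:mono} we may assume that $Y$ is large. Let $j\asymp\log Y$ be maximal such that all words of length $\ell=j(L+1)+L$ lie in $B(Y)$. The sets $uB(Y/K(u))$ with $|u|=\ell$ are disjoint subsets of $B(2Y)$. Hence
\begin{equation}\label{eq:mass}
\sum_{|u|=\ell}K(u)^{-2\delta}\ll1 .
\end{equation}

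Write such a word as $u=v_0s_1v_1\cdots s_jv_j$ with $s_i\in S$ and $|v_i|=L$. For $v=\mat abcd$ of length $L$, put $x(v)=c/a$ and $y(v)=b/a$. Let $\tilde v=a\cdot{}^t(1,x(v))\,(1,y(v))$ be the rank one matrix obtained by replacing $d$ with $d-1/a$. Then $\tilde v\le v\le(1+\theta)\tilde v$ entrywise, where $\theta=\theta(L)\to0$ as $L\to\infty$. All matrices involved are non-negative, so $\tilde K(u)\le K(u)\le(1+\theta)^{j+1}\tilde K(u)$, where
\[
\tilde K(u)=\prod_{i=0}^jK(v_i)\ \prod_{i=1}^j\Big[(1,y(v_{i-1}))\;s_i\;{}^t(1,x(v_i))\Big].
\]
Define $\nu(u)=\tilde K(u)^{-2\delta}\ge K(u)^{-2\delta}$ on words of length $\ell$. By \eqref{eq:mass}, its mass is $\|\nu\|_1\ll(1+\theta)^{2j}$.

The brackets lie in $[1,C]$, with $C$ independent of $L$. Once the $v_i$ are fixed, $\nu$ is a product of weights on the individual $s_i$. So Lemma \ref{lem:gap} gives $\|\pi(\nu)\|_\op\le\rho^j\|\nu\|_1$ for non-trivial irreducible $\pi$, with $\rho<1$ independent of $L$. Separating the constant component, we get
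\begin{equation}\label{eq:nu}
\|\nu*\one_{B(X)}\|_{(q)}\ll(1+\theta)^{2j}X^{2\delta}\big(\rho^jP_q(X)^{1/2}+q^{-3/2}\big).
\end{equation}
Choose $L$ so that $(1+\theta)^2<\min(1/\rho,\sqrt2)$. Then $(1+\theta)^{2j}\rho^j\ll Y^{-c}$ and $(1+\theta)^{2j}\le Y^{1/2}$.

An element of $B(XY)$ of length less than $\ell$ lies in $B(X)$. Any other element is $u\omega$ with $|u|=\ell$, with $K(u)\sim Y_1$ for some dyadic $Y_1\le Y$, and with $\omega\in B(XY/Y_1)$. By \eqref{eq:cover},
\[
\one_{B(XY)}\ll\one_{B(X)}+\sum_{Y_1}Y_1^{2\delta}\ \nu*\one_{B(X)}*\one_{B(CY/Y_1)} .
\]
Thus $C_q(XY)^{1/2}\ll C_q(X)^{1/2}+Y^{2\delta}(\log Y)\|\nu*\one_{B(X)}\|_{(q)}$, and the lemma follows from \eqref{eq:nu}.
\end{proof}

Let $\kappa=\min\big(\frac14,\frac1{2\alpha}-\frac k{2\delta}\big)>0$. For $1\le D\le N^\alpha$, take $X=D^{k/(2\delta)}$ and $Y=D^\kappa$, so that $XY\le N^{1/2}$. Lemmas \ref{lem:mono} and \ref{lem:gain} and Proposition \ref{prop:flat} show that, for some $c_1>0$,
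\begin{equation}\label{eq:better}
\sum_{d\sim D}P_d(N^{1/2})\ll D^{-1-c_1}\qquad(1\le D\le N^\alpha).
\end{equation}

\subsection{Smoothing}

Let $H$ be a small power of $N$, to be chosen below. Let $W$ be a smooth non-increasing function, equal to $1$ on $(-\infty,1-1/H]$ and to $0$ on $[1,\infty)$, with $W^{(i)}\ll_iH^i$. Put $\mu_N(\gamma)=W(\|\gamma\|^2/N^2)$ for $\gamma\in\Gamma$.

The indicator of the ball lies between $\mu_N$ and $\mu_{N'}$, where $N'=N(1-1/H)^{-1/2}$. By \eqref{eq:MOW} with $q=1$, the masses of these two functions differ by $O(N^{2\delta}(H^{-1}+N^{-\Theta}))$. Since $\beta(q,r)\ll q^{-1+\eps}$, it suffices to save a power of $N$ in $\sum_{q\le N^\alpha}E_\mu(q)$ for $\mu=\mu_N$ and $\mu=\mu_{N'}$. (Adjoining $I$ to $\Gamma_\cA$ changes the sum by $O(N^\alpha)$.) The two cases are alike, and we treat $\mu=\mu_N$. By Lemma \ref{lem:char}, we must show that
\begin{equation}\label{eq:goal}
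\sum_{1<d\le N^\alpha}F_\mu(d)/d\ll N^{2\delta-c}.
\end{equation}

\subsection{Small Moduli}

The function $\mu$ is an average of indicators of balls of radius $\asymp N$. So \eqref{eq:MOW} gives $F_\mu(d)\ll d^CN^{2\delta-\Theta}$ for $d>1$. Hence there is $\alpha_0>0$, independent of $H$, such that the terms $d\le N^{\alpha_0}$ satisfy \eqref{eq:goal}.

\subsection{Large Moduli}

Put $X=N^{1/2}$. The elements of $B(X)$ contribute to $F_\mu(d)$ at most
\[
|B(X)|\sum_{\pi\in\widehat G_d^*}\dim\pi\ll d^{2+\eps}C_d(X).
\]
Let $\Xi\subset B(CX)$ be the set of words outside $B(X)$ whose proper prefixes all lie in $B(X)$. Every $\gamma\notin B(X)$ is uniquely $\xi\omega$ with $\xi\in\Xi$ and $\omega\in\Gamma$. If $\mu(\xi\omega)\ne0$, then $\omega\in B(X)$. Moreover
\[
\mu(\xi\omega)=W(\tr(A_1A_2)),\qquad A_1={}^t\xi\,\xi/X^2,\quad A_2=\omega\,{}^t\omega/X^2,
\]
and $(A_1,A_2)$ lies in a fixed bounded subset of $\R^8$. Multiply $W(\tr(A_1A_2))$ by a fixed smooth cutoff equal to $1$ on this set, and expand in a Fourier series on a large box. The coefficients have $\ell^1$ norm $O(H^9)$. Each term has the form $f_1(\xi)f_2(\omega)$ with $|f_1|,|f_2|\le\one_{B(CX)}$. So Lemmas \ref{lem:HS} and \ref{lem:mono} give
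\[
F_\mu(d)\ll H^9d^{2+\eps}N^{2\delta}P_d(N^{1/2}).
\]
By \eqref{eq:better}, the terms $d>N^{\alpha_0}$ contribute $O(H^9N^{2\delta-c_1\alpha_0+\eps})$ to \eqref{eq:goal}. Taking $H=N^{c_1\alpha_0/10}$ completes the proof of Theorem \ref{thm:ball}. \qed

\section{Proofs of Theorem \ref{thm:coll} and Proposition \ref{prop:flat}}\label{sec:coll}

\subsection{Two Lemmas}

Call a pair $(\xi,\xi')\in\Gamma^2$ \emph{balanced} if $K(\xi)\asymp K(\xi')$. The implied constants will always depend only on $\cA$. Remove the longest common prefix, and then the longest common suffix of what is left, to get
\[
\xi=u\zeta w,\qquad\xi'=u\zeta'w .
\]
We call $(\zeta,\zeta')$ the \emph{core} of the pair, and $K(\zeta)\asymp K(\zeta')$ its \emph{size}. The matrices $\xi^{-1}\xi'$ and $\xi'\xi^{-1}$ are conjugate to $\zeta^{-1}\zeta'$ in $\SL_2(\Z)$, and $\xi'-\xi$ has the same content as $\zeta'-\zeta$. Only cores of balanced pairs are considered.

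\begin{lem}\label{lem:core}
Let $(\zeta,\zeta')$ be a core of size $T$.
\begin{enumerate}
\item[(a)] We have $1+|\tr(\zeta^{-1}\zeta')|\asymp T^2$.
\item[(b)] Only $O(1)$ cores give the same matrix $\zeta^{-1}\zeta'$.
\item[(c)] It is the core of $O((X/T)^{2\delta}\log2X)$ pairs in $B(X)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma=\mat abcd=g_{a_1}\cdots g_{a_n}$ with $n\ge4$, and put $x(\gamma)=c/a$ and $y(\gamma)=b/a$. Then $x(\gamma)=[0;a_1,a_2,z]$, where $1+1/(A+1)\le z\le A+1$ and $A=\max\cA$. So $x(\gamma)$ lies in a fixed compact subset of the open interval $\{[0;a_1,a_2,z]:z>1\}$. These intervals are disjoint for distinct pairs $(a_1,a_2)$. The same holds for $y(\gamma)=x({}^t\gamma)$ and the last two letters.

If $T$ is large, then $\zeta$ and $\zeta'$ are long words which differ in their first generator and in their last generator. Writing $a,x,y$ and $a',x',y'$ for their parameters, we get $|x-x'|\asymp|y-y'|\asymp1$. Using $d=axy+1/a$, one computes
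\[
\tr(\zeta^{-1}\zeta')=aa'(x-x')(y-y')+a/a'+a'/a .
\]
This proves (a), the case of bounded $T$ being trivial.

By (a), two cores with the same matrix have comparable sizes, so in (b) we may assume that $T$ is large. The second core is $(h\zeta,h\zeta')$ for some $h\in\SL_2(\Z)$. The first columns of $\zeta$ and $\zeta'$ have length $\asymp T$ and make an angle $\asymp1$. Their images under $h$ have length $O(T)$, so $\|h\|\ll1$.

For (c), the number of pairs $(u,w)$ is $\ll\sum_{u\in B(X)}(X/(TK(u)))^{2\delta}\ll(X/T)^{2\delta}\log 2X$.
\end{proof}

The second lemma is standard.

\begin{lem}\label{lem:roots}
An integral binary quadratic form of discriminant $\Delta\ne0$ has $O(n^\eps\gcd(n,\Delta))$ zeros in $\PP^1(\Z/n\Z)$.
\end{lem}

\begin{proof}
By the Chinese remainder theorem, and using two affine charts, it suffices to show that a polynomial $f(x)=ax^2+bx+c$ with $b^2-4ac=\Delta$ has at most $2\gcd(p^j,\Delta)$ roots modulo $p^j$. We may assume that $p^j\nmid\Delta$. Since $f'^2=\Delta+4af$, the valuation of $f'$ at any root is $e=v_p(\Delta)/2<j/2$.

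For two roots $x,y$, the number $(x-y)(a(x+y)+b)$ is divisible by $p^j$. So roots which agree modulo $p^{e+1}$ agree modulo $p^{j-e}$. Also, there are no three roots $x,y,z$ whose differences all have valuation $e$. Otherwise $a(x+y)+b$, $a(x+z)+b$ and $a(y+z)+b$, and hence $f'(x)$, would be divisible by $p^{j-e}$. So there are at most $p^e\cdot2\cdot p^e$ roots.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coll}}

Since $K(\gamma)\le\|\gamma\|$, it is enough to prove that
\begin{equation}\label{eq:coll}
\sum_{q\sim Q}C_q(X)\ll Q^\eps X^{2\delta}\big(Q+X^2/Q^2\big)\qquad(1\le X\le Q^2).
\end{equation}
We may assume that $Q$ is large. Split $B(X)$ into dyadic shells according to $K$. By Cauchy--Schwarz we may count only balanced pairs, at the cost of a factor $\log2X$. The pairs $\xi=\xi'$ contribute $O(QX^{2\delta})$. Any other pair is counted $O(Q^\eps)$ times, and only if the content of $\xi'-\xi$ is at least $Q$.

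For dyadic $T,R\ge1$, let $\cN$ be the number of cores $(\zeta,\zeta')$ of size $\asymp T$ for which the content $m$ of $\zeta'-\zeta$ satisfies $m\asymp T/R$. We need only consider $Q\ll T\le X$ and $R\ll T/Q$. As $X\le Q^2$, this implies $R^2\ll T$. We will show that
\begin{equation}\label{eq:N}
\cN\ll T^{2\delta+\eps}R^2 .
\end{equation}
By Lemma \ref{lem:core}(c), these cores then account for $O(X^{2\delta+\eps}R^2)$ pairs. Since $R\ll X/Q$, this gives \eqref{eq:coll}.

\subsubsection*{Step 1: Switching the modulus}
Write $\zeta'-\zeta=mM$, where $M$ has content $1$. We have $m^2\det M=2-\tr(\zeta^{-1}\zeta')$, and $T$ is large. So Lemma \ref{lem:core}(a) gives
\begin{equation}\label{eq:M}
\|M\|\ll R,\qquad|\det M|\asymp R^2 .
\end{equation}
Let $M^*$ be the adjugate of $M$. The adjugate is linear, so $mM^*=\zeta'^{-1}-\zeta^{-1}$. Therefore
\begin{equation}\label{eq:switch}
\zeta M^*\zeta'=-M ,
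\end{equation}
an identity in which $m$ no longer appears. It shows that $\zeta$ and $M$ determine $\zeta'$. It also shows that $\zeta$ maps the lattice $M^*\Z^2$ onto $M\Z^2$.

Cut $\zeta=\zeta_1\zeta_2$ at scale $T^{1/2}$. Then $K(\zeta_1)\asymp K(\zeta_2)\asymp T^{1/2}$, and
\[
\zeta_1^{-1}M\Z^2=\zeta_2M^*\Z^2 .
\]
Let $Z_i(M)$ be the set of all $\zeta_i$ which arise from cores counted by $\cN$ with the given $M$. Apply Cauchy--Schwarz in $M$ and in the common lattice. This gives $\cN^2\le\cN_1\cN_2$, where
\begin{align*}
\cN_1&=\#\{(M,\omega,\omega'):\ \omega,\omega'\in Z_1(M),\ g=\omega'\omega^{-1}\text{ preserves }M\Z^2\},\\
\cN_2&=\#\{(M,\omega,\omega'):\ \omega,\omega'\in Z_2(M),\ g=\omega^{-1}\omega'\text{ preserves }M^*\Z^2\}.
\end{align*}
We split each count according to whether $\Delta=(\tr g)^2-4$ vanishes.

\subsubsection*{Step 2: The terms with $\Delta\ne0$}
There are $O(T^{2\delta})$ pairs $(\omega,\omega')$. Fix one of them. Since $M$ has content $1$, the group $\Z^2/M\Z^2$ is cyclic of order $n=|\det M|$. So $M\Z^2=\Z v+n\Z^2$ for a point $v\in\PP^1(\Z/n\Z)$. If $g$ preserves this lattice, then $v$ is a zero modulo $n$ of the form $\det(v,gv)$, whose discriminant is $\Delta$. By Lemma \ref{lem:roots}, the number of possible lattices is
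\[
\ll\sum_{n\ll R^2}n^\eps\gcd(n,\Delta)\ll T^\eps R^2 .
\]
If $M$ and $M'$ satisfy \eqref{eq:M} and give the same lattice, then $M^{-1}M'$ is an integer matrix of norm $O(1)$. So each lattice comes from $O(1)$ matrices $M$. The same argument applies to $M^*$. Hence these terms contribute $O(T^{2\delta+\eps}R^2)$ to $\cN_1$ and to $\cN_2$.

\subsubsection*{Step 3: The terms with $\Delta=0$}
The pair $(\omega,\omega')$ is balanced, and its core has bounded size by Lemma \ref{lem:core}(a). Given $\omega$, the word $\omega'$ is determined by the core and its position, so it has $O(\log T)$ possible values. It remains to bound $\sum_M|Z_i(M)|$.

Let $i=1$, and consider a core counted by $\cN$. Let $u$ be the prefix obtained by cutting $\zeta_1$ at scale $R$. Let $w$ be the suffix obtained by cutting $\zeta'$ from the right at scale $R$. Since $R\ll T^{1/2}$, we have $K(u)\asymp K(w)\asymp R$. The words $u^{-1}\zeta$ and $\zeta'w^{-1}$ have norm $O(T/R)$. So $u^{-1}\zeta w^{-1}$ and $u^{-1}\zeta'w^{-1}$ both have norm $O(T)$. Subtracting and dividing by $m$, we see that $M$ lies in the convex body
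\[
\mathcal K=\{Y\in M_{2\times2}(\R):\ \|Y\|\le CR,\ \|u^{-1}Yw^{-1}\|\le CR\}.
\]
The linear map $Y\mapsto u^{-1}Yw^{-1}$ has largest singular value $\asymp R^2$. Hence $\mathcal K$ lies in a slab of width $O(1/R)$, and has volume $O(R^2)$.

Write $u=u_1u_2$ and $w=w_2w_1$, with all four factors of norm $\asymp R^{1/2}$. Let $E_{ij}$ be the matrix units. If $C$ is large enough, $\mathcal K$ contains the four matrices $u_1E_{ij}w_1$, which form a basis of $M_{2\times2}(\Z)$. Translate the half-open parallelepiped that they span by the integer points of $\mathcal K$. The translates are disjoint, have volume $1$, and lie in $5\mathcal K$. So $\mathcal K$ contains $O(R^2)$ integer points.

There are $O(T^\delta)$ choices for $\zeta_1$, which determines $u$, and $O(R^{2\delta})$ choices for $w$. Thus
\[
\sum_M|Z_1(M)|\ll T^\delta R^{2\delta+2}\ll T^{2\delta}R^2 .
\]
For $i=2$, take $w$ to be a suffix of $\zeta_2$ and $u$ a prefix of $\zeta'$, and argue in the same way. Together with Step 2, this proves \eqref{eq:N}, and hence Theorem \ref{thm:coll}. \qed

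\subsection{Proof of Proposition \ref{prop:flat}}

For $\sigma,x>0$, let $\mathrm H(\sigma,x)$ be the statement that
\[
\sumf_{q\sim Q}P_q(Q^x)\ll Q^{1-\sigma+\eps}\qquad\text{for all }Q\ge1 .
\]
By \eqref{eq:coll}, the statement $\mathrm H(2\delta x,x)$ holds for $0<x\le3/2$. The next lemma is needed only when $\delta<2/3$.

\begin{lem}\label{lem:step}
Let $\delta>1/2$, $\sigma\le2\delta x$ and $\sigma':=\sigma+2\delta-1\le2$. Then $\mathrm H(\sigma,x)$ implies $\mathrm H(\sigma',x+1)$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:flat}, assuming Lemma \ref{lem:step}]
Put $\sigma_0=4\delta-k(2\delta-1)$. By \eqref{eq:k}, we have $k\ge2$ and $0<\sigma_0\le3\delta$. So $\mathrm H(\sigma_0,\sigma_0/(2\delta))$ holds. Apply the lemma $k-2$ times; the condition $\sigma\le2\delta x$ is preserved at each step. We arrive at $\mathrm H(2,k/(2\delta))$. The proposition now follows from Lemma \ref{lem:mono}.
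\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Put $X=Q^x$. By \eqref{eq:cover} and Cauchy--Schwarz,
\[
C_q(XQ)\ll Q^\eps\sum_{f_1,f_2}\|f_1*f_2\|_{(q)}^2,
\]
where $f_1$ and $f_2$ run over the indicators of the dyadic shells of $B(X)$ and $B(CQ)$. By Plancherel's formula and \eqref{eq:dim},
\[
\|f_1*f_2\|_{(q)}^2\ll\frac{q^{1+\eps}}{|G_q|}\sum_\pi\|\pi(f_1)\|_\HS^2\|\pi(f_2)\|_\HS^2,
\]
where $\pi$ runs over all irreducible representations of $G_q$. Now $\|\pi(f_i)\|_\HS^2=\sum f_i(\xi)f_i(\xi')\chi_\pi(\xi^{-1}\xi')$, and this number is real. The orthogonality of the columns of the character table gives
\begin{equation}\label{eq:class}
C_q(XQ)\ll Q^{1+\eps}\sum_{(\xi,\xi')}\sum_{(\omega,\omega')}\frac{\one_{\{g,\,g'\text{ conjugate in }G_q\}}}{|\mathrm{Cl}_q(g)|},\qquad g=\xi^{-1}\xi',\quad g'=\omega^{-1}\omega' .
\end{equation}
Here the sums are over balanced pairs in $B(X)^2$ and $B(CQ)^2$ respectively, and $\mathrm{Cl}_q(g)$ is the conjugacy class of $g$ in $G_q$.

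Write $q=de$, where $d$ is the product of the primes $p\mid q$ with $g\equiv\pm I\ (p)$. Non-central classes of $G_p$ have at least $(p^2-1)/2$ elements, so $|\mathrm{Cl}_q(g)|\gg e^{2-\eps}$. Conjugacy implies that $g'$ is also scalar modulo $d$, and that $e$ divides $\tr g-\tr g'$.

Sum \eqref{eq:class} over square-free $q\sim Q$, and restrict to $d\sim D$ with $1\le D\ll Q$, so that $e\asymp Q/D$. Given $d$, $g$ and $g'$, there are $O(Q^\eps)$ values of $e$ if $\tr g\ne\tr g'$, and $O(Q/D)$ values otherwise. Therefore
\begin{equation}\label{eq:U}
\sumf_{q\sim Q}P_q(XQ)\ll\frac{Q^\eps}{(XQ)^{4\delta}}\max_D\Big(\frac{D^2}Q\,\mathcal U_1+D\,\mathcal U_2\Big).
\end{equation}
Here $\mathcal U_1$ counts the tuples $(d,\xi,\xi',\omega,\omega')$ with $d\sim D$ square-free and with $g,g'$ scalar modulo $d$. The number $\mathcal U_2$ counts those which also have $\tr g=\tr g'$.

There are $O(d^\eps)$ scalars $\lambda\in G_d$. For each of them and any $Y\ge1$, Cauchy--Schwarz shows that at most $C_d(Y)$ pairs in $B(Y)^2$ satisfy $\xi'\equiv\lambda\xi\ (d)$. Using $\mathrm H(\sigma,x)$ and both parts of Lemma \ref{lem:mono}, we get
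\[
\mathcal U_1\ll Q^\eps(XQ)^{4\delta}\sumf_{d\sim D}P_d(X)P_d(CQ)\ll Q^\eps(XQ)^{4\delta}D^{1-\sigma-2\delta}.
\]
The contribution of $\mathcal U_1$ to \eqref{eq:U} is thus $\ll D^{2-\sigma'}Q^{-1+\eps}\ll Q^{1-\sigma'+\eps}$.

In $\mathcal U_2$, Lemma \ref{lem:core}(a) shows that the cores of both pairs have size $\asymp T$, for a common dyadic $T\ll Q$. Fix $T$ and $d$. By the bound just used, the number of choices for the first core is
\[
\ll d^\eps C_d(CT)\ll Q^\eps T^{4\delta}(T^{-2\delta}+D^{-2\delta})\le Q^\eps T^{4\delta}(T^{-1}+D^{-1}).
\]
This core fixes the common trace $t$. The matrix of the second core has entries $O(T^2)$. Its diagonal entries are $a$ and $t-a$, with $a^2\equiv1\ (d)$. The product of its other two entries is $a(t-a)-1$. This is non-zero unless $t=\pm2$, in which case $T\ll1$. By the divisor bound and Lemma \ref{lem:core}(b), there are $O(Q^\eps(1+T^2/D))$ choices for the second core. Apply Lemma \ref{lem:core}(c) to both pairs and sum over $d$. We obtain
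\[
D\,\mathcal U_2\ll Q^\eps(XQ)^{2\delta}\max_{1\le T\ll Q}\Big(\frac1T+\frac1D\Big)(D^2+DT^2)\ll Q^{2+\eps}(XQ)^{2\delta}.
\]
Since $X^{2\delta}\ge Q^\sigma$, the contribution of $\mathcal U_2$ to \eqref{eq:U} is $\ll Q^{2-2\delta-\sigma+\eps}=Q^{1-\sigma'+\eps}$.
\end{proof}

\section{Proof of Theorem \ref{thm:half}}\label{sec:half}

Put $v={}^t(2,1)$ and $J=\mat0{-1}10$. We use the word
\[
\gamma_0=g_1g_1g_1g_2=\begin{pmatrix}8&3\\5&2\end{pmatrix}=2\,v\,{}^tv+J,
\]
which we take from Mercat \cite{Mer13}; see also \cite[\S4]{KKOS}. The monoid $\Gamma$ is closed under transposition, and $\gamma J\,{}^t\gamma=J$ for $\gamma\in\Gamma$. Hence
\[
2|\gamma v|^2=\tr(\gamma\,\gamma_0\,{}^t\gamma)\in\cT_\cA .
\]
Let $\eta$ and $\aleph$ be as in \S\ref{sec:pfmain}. Put $X=N^{1/4-\eta}$ and
\[
a_N(n)=\#\{(\xi,\fa,\omega)\in B(X)\times\aleph\times B(X):\ |\xi\fa\omega v|^2=n\}.
\]
This sequence is supported on $n\ll N^{1-2\eta}$, and $|\fA|\asymp|\aleph|X^{4\delta}$.

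For square-free $q$, let $I_q$ be the set of zeros of $x^2+y^2$ in $\PP^1(\Z/q\Z)$. Then $|I_q|\ll q^\eps$, and $q$ divides $|\gamma v|^2$ if and only if $\gamma v\in I_q$. Put $\beta(q)=|I_q|/|\PP^1(\Z/q\Z)|$. This is multiplicative, with $\beta(p)=(1+\chi_4(p))/(p+1)$. It satisfies \eqref{eq:linear} by Mertens's theorem for the primes $p\equiv1\ (4)$.

Fix $z\in I_q$. On $\PP^1(\Z/q\Z)$, let $f$ and $f_z$ be the functions which count the points $\omega v$ and $\xi^{-1}z$, for $\omega,\xi\in B(X)$. The group $G_q$ acts transitively, so \eqref{eq:aleph} applies to the functions of mean zero. The number of triples with $\fa\omega v=\xi^{-1}z$ is therefore
\[
\frac{|\fA|}{|\PP^1(\Z/q\Z)|}+O\Big(N^{-c}|\aleph|\big(\|f\|_2^2+\|f_z\|_2^2\big)\Big).
\]

The quantity $\|f\|_2^2$ counts the pairs with $q\mid\det(\omega v,\omega'v)$. This determinant vanishes only for $\omega=\omega'$. Indeed, $\omega v$ is the first column of $\omega g_1g_1$, and a rational number has only one continued fraction of even length.

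The quantity $\|f_z\|_2^2$ counts the pairs for which $\xi'\xi^{-1}=\mat abcd$ fixes $z$. Writing $z=(1:i)$ with $i^2\equiv-1$, this says that $b+c\equiv i(a-d)$. So $q$ divides $(b+c)^2+(a-d)^2$, an integer which vanishes only for $\xi'\xi^{-1}\in\{\pm I,\pm J\}$.

By the divisor bound, the total error over $q\le\cQ\le N$ and $z\in I_q$ is
\[
\ll N^{-c+\eps}|\aleph|\big(\cQ X^{2\delta}+X^{4\delta}\big).
\]
This is $O(N^{-c+\eps}|\fA|)$ for $\cQ=X^{2\delta}=N^{\delta/2-2\delta\eta}$. Since $\eta$ is arbitrary, the theorem follows. \qed

\begin{thebibliography}{MOW19}

\bibitem[BGS10]{BGS10} J.~Bourgain, A.~Gamburd and P.~Sarnak. Affine linear sieve, expanders, and sum-product. \emph{Invent. Math.} 179 (2010), 559--644.

\bibitem[BGS11]{BGS11} J.~Bourgain, A.~Gamburd and P.~Sarnak. Generalization of Selberg's 3/16 theorem and affine sieve. \emph{Acta Math.} 207 (2011), 255--290.

\bibitem[BK16]{BK16} J.~Bourgain and A.~Kontorovich. Beyond expansion III: reciprocal geodesics. arXiv:1610.07260.

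\bibitem[BK17]{BK17} J.~Bourgain and A.~Kontorovich. Beyond expansion II: low-lying fundamental geodesics. \emph{J. Eur. Math. Soc.} 19 (2017), 1331--1359.

\bibitem[BK18]{BK18} J.~Bourgain and A.~Kontorovich. Beyond expansion IV: traces of thin semigroups. \emph{Discrete Anal.} 2018, Paper No.~6.

\bibitem[CM23]{CM} I.~Calder\'on and M.~Magee. Explicit spectral gap for Schottky subgroups of $\SL(2,\Z)$. arXiv:2303.17950.

\bibitem[FH91]{FH91} W.~Fulton and J.~Harris. \emph{Representation Theory: A First Course}. Springer, 1991.

\bibitem[Gam02]{Gam02} A.~Gamburd. On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\Z)$. \emph{Israel J. Math.} 127 (2002), 157--200.

\bibitem[Gre01]{Gre01} G.~Greaves. \emph{Sieves in Number Theory}. Springer, 2001.

\bibitem[Hen89]{Hen89} D.~Hensley. The distribution of badly approximable numbers and continuants with bounded digits. In \emph{Th\'eorie des nombres (Quebec, 1987)}, 371--385. de Gruyter, 1989.

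\bibitem[Jen04]{Jen04} O.~Jenkinson. On the density of Hausdorff dimensions of bounded type continued fraction sets: the Texan conjecture. \emph{Stoch. Dyn.} 4 (2004), 63--76.

\bibitem[KKOS26]{KKOS} S.~Kadyrov, A.~Kazin, A.~Orynbassar and N.~Shynarbek. Bounded continued fractions and quadratic orders in $\mathbb Q(\sqrt{127})$. arXiv:2610.16530.

\bibitem[MOW19]{MOW19} M.~Magee, H.~Oh and D.~Winter. Uniform congruence counting for Schottky semigroups in $\SL_2(\Z)$, with an appendix by J.~Bourgain, A.~Kontorovich and M.~Magee. \emph{J. Reine Angew. Math.} 753 (2019), 89--135.

\bibitem[McM09]{McM09} C.~T. McMullen. Uniformly Diophantine numbers in a fixed real quadratic field. \emph{Compos. Math.} 145 (2009), 827--844.

\bibitem[Mer13]{Mer13} P.~Mercat. Construction de fractions continues p\'eriodiques uniform\'ement born\'ees. \emph{J. Th\'eor. Nombres Bordeaux} 25 (2013), 111--146.

\bibitem[SX91]{SX91} P.~Sarnak and X.~Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} 64 (1991), 207--227.

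\bibitem[Sel65]{Sel65} A.~Selberg. On the estimation of Fourier coefficients of modular forms. \emph{Proc. Sympos. Pure Math.} 8 (1965), 1--15.

\bibitem[Shk26]{Shk} I.~D. Shkredov. On some results of Korobov and Larcher and Zaremba's conjecture. arXiv:2603.14116.

\bibitem[Soa23]{Soa} L.~Soares. Explicit spectral gap for Hecke congruence covers of arithmetic Schottky surfaces. arXiv:2305.02228.

\bibitem[Zha26]{Zha} X.~Zhang. Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture. arXiv:2605.02518.

\end{thebibliography}

\end{document}
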